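# The telescope conjecture for noncommutative noetherian domains

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Smashing subcategories and their transport
3. Dense orders and the quarter plane
4. Weyl algebras and differential operators
5. Enveloping algebras and a local-global principle
6. A local ring without Koszul complexes

## 1 Introduction

The familiar localizations of a derived category arise by killing perfect complexes. To invert an element of a ring one kills its cone, and to remove a closed subset from an affine scheme one kills a Koszul complex. Every localization of this kind commutes with direct sums. The telescope conjecture asserts the converse. In this paper we decide it for all Weyl algebras over fields, for the rings of differential operators on smooth affine complex varieties, and for the enveloping algebras of complex nilpotent Lie algebras. We first recall the statement and what was known about it.

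**Definition 1.1.** Let $R$ be a ring. A localizing subcategory $\mathcal K\subset D(R)$ is *smashing* if the inclusion has a right adjoint that preserves direct sums. The *telescope conjecture holds for $R$* if every smashing subcategory of $D(R)$ is generated by the perfect complexes it contains.

The question was first asked for spectra by Bousfield and Ravenel, and there it was answered negatively in [BHLS23]. For rings, the main positive results are the following.

**Theorem 1.2.** *The telescope conjecture holds for*

1. *commutative noetherian rings (Neeman [Ne92a]);*
2. *hereditary rings (Krause–Šťovíček [KS10, Theorem A]);*
3. *Azumaya algebras over commutative noetherian rings (Antieau [An14]).*

The first counterexample is due to Keller [Ke94]. It rests on a nonzero idempotent ideal inside the Jacobson radical, and Nakayama's lemma excludes such ideals in a noetherian ring. Frolov has recently found a counterexample among smooth and proper stable categories [Fr26, Theorem 1.3]. As far as we know, no counterexample among noetherian domains was known, and the conjecture was undecided already for the second Weyl algebra. Our first result shows that, for differential operators, Theorem 1.2 lists all cases in which it is true.

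**Theorem 1.3.**

1. *Let $k$ be a field. The telescope conjecture holds for the Weyl algebra $A_n(k)$ if and only if $n\le 1$ or $k$ has positive characteristic.*
2. *Let $X$ be a smooth connected affine variety over $\mathbb C$. The telescope conjecture holds for the ring $\mathcal D(X)$ of differential operators if and only if $\dim X\le 1$.*

In particular, it can fail for a simple noetherian domain of global dimension two. For enveloping algebras both answers occur in new cases, and the global dimension does not decide between them.

**Theorem 1.4.** *Let $\mathfrak g$ be a finite-dimensional complex Lie algebra.*

1. *If $\mathfrak g$ is nilpotent, the telescope conjecture holds for $U(\mathfrak g)$ if and only if all coadjoint orbits have dimension at most two.*
2. *If $\mathfrak g$ is semisimple of rank at least two, it fails for $U(\mathfrak g)$.*

So it holds for every nilpotent Lie algebra with an abelian ideal of codimension one, and fails for the Heisenberg algebra of dimension five. It also fails for the group algebra of the corresponding discrete Heisenberg group, over every field (Corollary 4.4). We do not decide the case $\mathfrak g=\mathfrak{sl}_2$.

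The counterexamples in these theorems depend on arbitrary choices. Our last result shows that the most natural smashing subcategory of a noetherian local ring can be a counterexample too.

**Theorem 1.5.** *For every field $k$ of characteristic zero there is a left and right noetherian local domain $S$ with residue field $k$ such that the localizing subcategory of $D(S)$ generated by $k$ is smashing and contains no nonzero perfect complex. In particular, no nonzero perfect complex over $S$ has homology of finite length.*

Two difficulties stand in the way of Theorems 1.3 and 1.4. The first is that examples of Keller's type need morphisms which can be factored indefinitely, and chain conditions seem to forbid them. The simplest category with such morphisms is the ordered set $\mathbb Q$. We show that its derived category is a localization of that of the locally finite ordered set $\mathbb N\times\mathbb N^{\mathrm{op}}$. The map between the two records the order statistics of an enumeration of $\mathbb Q$. The quarter plane can in turn be found among modules of finite length over a tensor product of two hereditary algebras.

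The second difficulty is that the positive half of Theorem 1.4 requires us to produce perfect complexes in a category known only to be smashing. We argue by induction on prime ideals, and use Thomason's lifting theorem for compact objects to pass from one stratum to the next.

The paper is organized as follows. Section 2 describes how the telescope conjecture passes from one category to another. Section 3 treats the quarter plane, and its main result is the criterion of Theorem 3.7. In Section 4 we apply it to differential operators. In Section 5 we prove a local-global principle and deduce Theorem 1.4. Section 6 proves Theorem 1.5 and can be read directly after Section 2.

## 2 Smashing subcategories and their transport

Our counterexamples are constructed in one small category and then moved to the rings of interest. This section contains the formal statements needed to move them, together with the lifting theorem used in Section 5.

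**Notation and terminology.**

1. Unless stated otherwise, $\mathcal A,\mathcal B,\mathcal C$ denote small idempotent complete stable $\infty$-categories, and functors between them are exact. When we form tensor products, everything is linear over a field $k$, and the reader may think of pretriangulated dg categories.
2. A functor $F:\mathcal B\to\mathcal A$ extends to $F:\operatorname{Ind}\mathcal B\to\operatorname{Ind}\mathcal A$. The extension has a right adjoint $F^R$, and $F^R$ preserves colimits.
3. We write $\operatorname{thick}(-)$ and $\operatorname{loc}(-)$ for the thick and the localizing subcategory generated by a class of objects. The right orthogonal of $\mathcal K$ is $\mathcal K^\perp$.
4. Modules are left modules unless stated otherwise, and $D(R)=\operatorname{Ind}\operatorname{Perf}(R)$.

**Definition 2.1.** A localizing subcategory $\mathcal K\subset\operatorname{Ind}\mathcal A$ is *smashing* if the inclusion has a right adjoint $\Gamma$ that preserves direct sums. We say that $\mathcal A$ *satisfies (TC)* if every smashing subcategory $\mathcal K$ equals $\operatorname{loc}(\mathcal K\cap\mathcal A)$.

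Equivalently, $\mathcal K$ is smashing if it is generated by a set of objects and $\mathcal K^\perp$ is closed under direct sums. Each object $X$ then lies in a unique triangle $\Gamma X\to X\to LX$ with $\Gamma X\in\mathcal K$ and $LX\in\mathcal K^\perp$. Both $\Gamma$ and $L$ preserve colimits.

**Lemma 2.2.** *Let $F:\mathcal B\to\mathcal A$ be a functor and $\mathcal K\subset\operatorname{Ind}\mathcal B$ a smashing subcategory. Then $\operatorname{loc}(F\mathcal K)$ is smashing.*

*Proof.* It is generated by a set, and its right orthogonal is $(F^R)^{-1}(\mathcal K^\perp)$. This is closed under direct sums. ∎

**Lemma 2.3.** *Let $q:\mathcal A\to\mathcal B$ be a functor such that $q^R$ is fully faithful. If $\mathcal A$ satisfies (TC), then so does $\mathcal B$.*

*Proof.* Let $\mathcal K\subset\operatorname{Ind}\mathcal B$ be smashing. The composite $\operatorname{Ind}\mathcal A\to\operatorname{Ind}\mathcal B\to\mathcal K^\perp$ has a fully faithful right adjoint that preserves sums. Hence its kernel $q^{-1}\mathcal K$ is smashing, and is generated by compact objects. Since $q$ is essentially surjective on Ind-categories, the images of these objects generate $\mathcal K$. ∎

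This applies to any Ore localization of rings.

**Lemma 2.4.** *Let $F:\mathcal B\to\mathcal A$ and $G:\mathcal A\to\mathcal C$ be functors. Suppose that $GF$ is a nonempty finite direct sum of shifts of a fully faithful functor $J$. If $\mathcal A$ satisfies (TC), then so does $\mathcal B$. In particular, (TC) passes to thick subcategories and to retracts.*

*Proof.* Let $\mathcal K\subset\operatorname{Ind}\mathcal B$ be smashing. By Lemma 2.2, the category $\mathcal K'=\operatorname{loc}(F\mathcal K)$ is generated by compact objects $a_\lambda$. We have $GF\mathcal K\subset J\mathcal K$, and therefore $G\mathcal K'\subset J\mathcal K$. Thus $Ga_\lambda=Jb_\lambda$ with $b_\lambda\in\mathcal K$. The objects $b_\lambda$ are compact, because $J$ is fully faithful and preserves colimits.

For $X\in\mathcal K$, a shift of $JX$ is a direct summand of $GFX$, and $GFX\in\operatorname{loc}(Jb_\lambda)$. Hence $X\in\operatorname{loc}(b_\lambda)$. ∎

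We also need the following classical theorem.

**Theorem 2.5** (Thomason [TT90], Neeman [Ne92b, Theorem 2.1]; see [And23, §2] for stable $\infty$-categories). *Let $\mathcal K_0\subset\operatorname{Ind}\mathcal A$ be generated by objects of $\mathcal A$. The quotient functor to $\operatorname{Ind}\mathcal A/\mathcal K_0$ preserves compact objects. For every compact object $c$ of the quotient, $c\oplus c[1]$ is the image of an object of $\mathcal A$.*

**Corollary 2.6.** *Let $\mathcal K\subset\operatorname{Ind}\mathcal A$ be localizing and put $\mathcal K_0=\operatorname{loc}(\mathcal K\cap\mathcal A)$. If $X\in\mathcal K$ becomes compact in $\operatorname{Ind}\mathcal A/\mathcal K_0$, then $X\in\mathcal K_0$.*

*Proof.* Choose $a\in\mathcal A$ which becomes isomorphic to $X\oplus X[1]$ in the quotient. As $\mathcal K_0\subset\mathcal K$, we have $a\in\mathcal K$. So $a\in\mathcal K_0$, and $X$ vanishes in the quotient. ∎

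## 3 Dense orders and the quarter plane

We now construct the example behind the negative statements of Theorems 1.3 and 1.4. Fix a field $k$. For a partially ordered set $P$, put $D(P)=\operatorname{Fun}(P^{\mathrm{op}},D(k))$. This category is compactly generated by the representable functors $h_p$, and we write $\operatorname{Perf}(P)$ for its compact objects.

We start from a known variant of Keller's example; compare [Ke94] and [Ef24, §4]. We include the short proof.

**Lemma 3.1.** *The category $\operatorname{Perf}(\mathbb Q)$ of the ordered set $\mathbb Q$ does not satisfy (TC).*

*Proof.* Let $\mathcal K\neq0$ be generated by the objects $\operatorname{colim}_{s<t}h_s$ for $t\in\mathbb Q$. Then $X\in\mathcal K^\perp$ if and only if $\lim_{s<t}X(s)=0$ for all $t$.

We claim that this holds if and only if every map $X(t)\to X(s)$ with $s<t$ vanishes on homology. Such a map factors through $\lim_{s<t}X(s)$, which gives one implication. For the other, compute the limit along a strictly increasing sequence converging to $t$ and use the Milnor sequence. The second condition is stable under direct sums, so $\mathcal K$ is smashing.

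The claim also shows that $\mathcal K^\perp$ contains the functor $k_t$ with value $k$ at $t$ and $0$ elsewhere. A nonzero compact object $C$ is represented by a nonzero bounded complex of finite sums of representables. After cancelling contractible summands, its differential has no nonzero component $h_t\to h_t$. Then $\operatorname{Hom}(C,k_t)$ has zero differential, and it is nonzero if $h_t$ occurs in $C$. Hence $C\notin\mathcal K$. ∎

From now on $P=\mathbb N\times\mathbb N^{\mathrm{op}}$, where $0\in\mathbb N$. Thus $(i,j)\le(i',j')$ means $i\le i'$ and $j\ge j'$. We call $i+j$ the *level* of $(i,j)$.

**Construction 3.2.** Choose an enumeration $t_0,t_1,\dots$ of $\mathbb Q$ without repetitions. Let $\varphi(i,j)$ be the element of $\{t_0,\dots,t_{i+j}\}$ which has exactly $i$ elements of this set below it and $j$ above it.

Let $a_0<\dots<a_n$ be the values of $\varphi$ on level $n$, and let $b_0<\dots<b_{n+1}$ be its values on level $n+1$. The second list arises from the first by inserting one number, so $b_i\le a_i\le b_{i+1}$. In other words,
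$$\varphi(i,j+1)\le\varphi(i,j)\le\varphi(i+1,j).$$
Therefore $\varphi:P\to\mathbb Q$ is an order preserving surjection.

**Lemma 3.3.** *For $s\le t$, the ordered set $\varphi^{-1}([s,t])$ has contractible nerve.*

*Proof.* Let $W_n$ be the set of its elements of level at most $n$. Let $n_0$ be the first index with $t_{n_0}\in[s,t]$. Then $W_{n_0}$ is a single point. It suffices to show that $W_n\subset W_{n+1}$ is a homotopy equivalence for $n\ge n_0$.

We use the following observation of Stong [St66]. Suppose that, in a finite ordered set, the elements strictly below $p$ have a largest member $p'$. Then sending $p$ to $p'$ is an order preserving retraction which is comparable with the identity. So deleting $p$ does not change the homotopy type. The same holds if the elements strictly above $p$ have a smallest member.

Let $p=(i,j)\in W_{n+1}$ have level $n+1$. In the notation of Construction 3.2, we have $\varphi(p)=b_i\in[s,t]$. Since $n\ge n_0$, some $a_l$ also lies in $[s,t]$.

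If $l\le i-1$, then $a_l\le a_{i-1}\le b_i$. Hence $a_{i-1}\in[s,t]$, that is, $(i-1,j)\in W_n$. An element $(i',j')<p$ of level at most $n+1$ has $j'\ge j$ and $i'\le i-1$. So $(i-1,j)$ is the largest element of $W_{n+1}$ strictly below $p$.

If $l\ge i$, then $b_i\le a_i\le a_l$, so $(i,j-1)\in W_n$. In the same way, this is the smallest element of $W_{n+1}$ strictly above $p$.

In both cases the element found lies in $W_n$. We can therefore delete the elements of level $n+1$ one after another. ∎

**Theorem 3.4.** *The functor $\varphi^*:D(\mathbb Q)\to D(P)$ is fully faithful. Consequently, $\operatorname{Perf}(\mathbb N\times\mathbb N^{\mathrm{op}})$ does not satisfy (TC).*

*Proof.* The left adjoint $\varphi_!$ sends $h_p$ to $h_{\varphi(p)}$. Both functors preserve colimits, so it suffices to check that $\varphi_!\varphi^*h_t\to h_t$ is an isomorphism for each $t$.

The value of $\varphi_!\varphi^*h_t$ at $s$ is the colimit of $\varphi^*h_t$ over $\{p:\varphi(p)\ge s\}^{\mathrm{op}}$. This diagram is the constant diagram $k$ on $\varphi^{-1}([s,t])^{\mathrm{op}}$, extended by zero. No arrow leaves this subset, so the extension by zero is a left Kan extension. The colimit is therefore the chain complex of the nerve of $\varphi^{-1}([s,t])$. It is $k$ for $s\le t$ by Lemma 3.3, and it is $0$ for $s>t$. The counit is the augmentation, so it is an isomorphism.

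The last assertion follows from Lemmas 2.3 and 3.1. ∎

To use this theorem, we need to recognize the two factors of $P$ inside other categories.

**Definition 3.5.** A *chain* in a $k$-linear category $\mathcal A$ is a family of objects $(M_i)_{i\in\mathbb Z}$ such that

1. $\operatorname{Ext}^n(M_i,M_j)=0$ for $n\neq0,1$ and all $i,j$;
2. $\operatorname{End}(M_i)=k$, and $\operatorname{Hom}(M_i,M_j)=0$ for $i\ne j$;
3. $\operatorname{Ext}^1(M_i,M_{i+1})\ne0$ for all $i$.

The remaining groups $\operatorname{Ext}^1(M_i,M_j)$ are arbitrary.

Let $\mathcal L$ be the category of perfect complexes of graded $k[x]$-modules with finite-dimensional homology, where $\deg x=1$. For $a\le b$ put $[a,b]=x^ak[x]/x^{b+1}k[x]$. For a graded module $M$, the free resolution of $[a,b]$ gives
$$\operatorname{RHom}([a,b],M)=\big(M_a\xrightarrow{\;x^{b+1-a}\;}M_{b+1}\big),\tag{$*$}$$
placed in cohomological degrees $0$ and $1$. The simple modules $[i,i]$ generate $\mathcal L$ and form a chain. Their only nonzero $\operatorname{Ext}^1$-groups are $\operatorname{Ext}^1([i,i],[i+1,i+1])=k$.

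**Lemma 3.6.**

1. *If $(M_i)$ is a chain, then $\mathcal L$ is a $k$-linear retract of $\operatorname{thick}(M_i:i\in\mathbb Z)$.*
2. *Both $\operatorname{Perf}(\mathbb N)$ and $\operatorname{Perf}(\mathbb N^{\mathrm{op}})$ embed fully faithfully into $\mathcal L$.*

*Proof.* (1) The full subcategory on the $M_i$ has a strictly unital minimal $A_\infty$-model; see [Se08, Chapter I]. An operation $m_n$ applied to $n$ classes of degree one lands in degree two, so it vanishes. The only other classes are multiples of identities. Hence this subcategory is quasi-equivalent to the graded category formed by the identities and the groups $\operatorname{Ext}^1(M_i,M_j)$, with zero differential and with zero products of classes of degree one.

The same description applies to the chain $([i,i])$. Choose a line in each $\operatorname{Ext}^1(M_i,M_{i+1})$ and a projection onto it, and send all other $\operatorname{Ext}^1$-groups to zero. This exhibits the second graded category as a retract of the first. Now pass to perfect modules.

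(2) By $(*)$, the complex $\operatorname{RHom}([-i,0],[-i',0])$ is $k$ in degree zero for $i\le i'$, spanned by the inclusion, and is zero otherwise. Likewise $\operatorname{RHom}([0,j],[0,j'])$ is $k$ in degree zero for $j\ge j'$, spanned by the projection, and is acyclic otherwise. So $h_i\mapsto[-i,0]$ and $h_j\mapsto[0,j]$ define the two embeddings. ∎

**Theorem 3.7.** *Let $(M_i)$ be a chain in $\mathcal A$ and $(M'_j)$ a chain in $\mathcal A'$. Then the thick subcategory $\mathcal B\subset\mathcal A\otimes_k\mathcal A'$ generated by the objects $M_i\boxtimes M'_j$ does not satisfy (TC). Neither does $\mathcal A\otimes_k\mathcal A'$.*

*Proof.* Tensor products of fully faithful functors are fully faithful. So $\mathcal B=\operatorname{thick}(M_i)\otimes\operatorname{thick}(M'_j)$, and Lemma 3.6 gives functors
$$\operatorname{Perf}(P)=\operatorname{Perf}(\mathbb N)\otimes\operatorname{Perf}(\mathbb N^{\mathrm{op}})\longrightarrow\mathcal L\otimes\mathcal L\longrightarrow\mathcal B\longrightarrow\mathcal L\otimes\mathcal L$$
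whose composite is fully faithful. Apply Theorem 3.4 and Lemma 2.4. ∎

## 4 Weyl algebras and differential operators

By the previous section, the Weyl algebras only require us to exhibit a chain of $A_1$-modules. A general variety is not a product, even Zariski locally. There we take the functor $G$ of Lemma 2.4 to be restriction to a small polydisc.

We use repeatedly that, for a nonzero element $a$ of a domain $R$, the module $R/Ra$ is perfect and $\operatorname{RHom}(R/Ra,M)=(M\xrightarrow{a}M)$.

**Lemma 4.1.** *Let $k$ have characteristic zero and $A_1=A_1(k)$. The modules*
$$M_{2i}=A_1/A_1(x-i),\qquad M_{2i+1}=A_1/A_1(\partial-i),\qquad i\in\mathbb Z,$$
*form a chain.*

*Proof.* On $M_{2i+1}=k[x]$, the element $\partial-j$ acts as $(i-j)+d/dx$. This is bijective for $j\ne i$, and surjective with kernel $k$ for $j=i$. The element $x-j$ acts injectively with cokernel $k$. The computation for $M_{2i}=k[\partial]$ is the same with the roles of $x$ and $\partial$ exchanged. ∎

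**Corollary 4.2.** *Let $k$ have characteristic zero and $n\ge2$. There is a thick subcategory of $\operatorname{Perf}(A_n(k))$, generated by holonomic modules, which does not satisfy (TC).*

*Proof.* For $n=2$, combine Lemma 4.1 and Theorem 3.7. In general, the $A_{n-2}$-module $\mathcal O=k[x_3,\dots,x_n]$ has $\operatorname{RHom}(\mathcal O,\mathcal O)=k$. So $-\boxtimes\mathcal O$ is fully faithful, and it preserves holonomic modules. ∎

*Proof of Theorem 1.3(1).* The negative cases follow from Corollary 4.2 and Lemma 2.4. In characteristic zero, $A_0(k)$ and $A_1(k)$ are hereditary [MR01, §7.5]. In positive characteristic, $A_n(k)$ is an Azumaya algebra over a polynomial ring. Theorem 1.2 covers these cases. ∎

The modules of Lemma 4.1 are in general irregular at infinity. For the comparison with sheaves we need a regular chain.

**Lemma 4.3.** *Let $\Delta\subset\mathbb C$ be an open disc. There is a chain of regular holonomic $A_1(\mathbb C)$-modules whose singular points in $\mathbb C$ all lie in $\Delta$.*

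*Proof.* Choose pairwise distinct points $a_i,b_i\in\Delta$ for $i\in\mathbb Z$, and put
$$M_{2i}=A_1/A_1(x-a_i),\qquad M_{2i+1}=A_1/A_1\big((x-b_i)\partial-\tfrac12\big)\cong\mathbb C[x,(x-b_i)^{-1}]\,(x-b_i)^{1/2}.$$
These modules are regular holonomic, simple and pairwise non-isomorphic, and $A_1$ is hereditary. This gives the first two conditions of Definition 3.5.

The element $x-a_j$ has one-dimensional cokernel on $M_{2i+1}$. The element $(x-b_j)\partial-\frac12$ raises the degree on $M_{2i}=\mathbb C[\partial]$ by exactly one, because $a_i\ne b_j$. So it also has one-dimensional cokernel. This gives the third condition. ∎

*Proof of Theorem 1.3(2).* If $d=\dim X\le1$, the ring $\mathcal D(X)$ is hereditary [MR01, §15.3], and Theorem 1.2 applies.

Let $d\ge2$. By Lemma 2.3 we may replace $X$ by a principal open subset. We may therefore assume that there is an étale map $\pi:X\to\mathbb A^d$. After a translation, some open subset $B\subset X(\mathbb C)$ maps biholomorphically onto a polydisc $\Delta^d$.

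Take the chain of Lemma 4.3. Let $\mathcal B\subset\operatorname{Perf}(A_d)$ be generated by the modules $M_i\boxtimes M_j\boxtimes\mathcal O$. As in Corollary 4.2, it does not satisfy (TC).

Put $F=\pi^*=\mathcal D(X)\otimes_{A_d}-$. Let $G$ send a perfect complex over $\mathcal D(X)$ to the restriction to $B$ of its analytic de Rham complex. We regard $G$ as a functor into the thick subcategory of complexes of sheaves on $B$ generated by its image. Then $GF=\operatorname{DR}(-)|_{\Delta^d}$. By Lemma 2.4 it suffices to show that this functor is fully faithful on $\mathcal B$.

Let $N,N'$ be two of the generators, and put $\mathcal H=R\mathcal Hom(\operatorname{DR}N,\operatorname{DR}N')$. The Riemann–Hilbert correspondence [HTT08, §7.2] says that $\operatorname{DR}$ is fully faithful on bounded complexes with regular holonomic cohomology. Hence
$$\operatorname{RHom}_{A_d}(N,N')\cong R\Gamma(\mathbb C^d,\mathcal H).$$
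It remains to see that restriction to $R\Gamma(\Delta^d,\mathcal H)$ is an isomorphism.

By the Künneth formula for constructible complexes, we may check this in one variable, for a complex which is locally constant outside a finite subset of $\Delta$. Choose a closed disc $\Delta'\subset\Delta$ containing that subset. The inclusion $\Delta\setminus\Delta'\subset\mathbb C\setminus\Delta'$ is a homotopy equivalence. So the claim follows from the Mayer–Vietoris sequence for $\mathbb C=\Delta\cup(\mathbb C\setminus\Delta')$. ∎

The criterion also applies to group algebras. Let $H$ be the discrete Heisenberg group with generators $x_1,y_1,x_2,y_2,q$, where $x_iy_i=qy_ix_i$ and all other pairs of generators commute. Its group algebra over a field is a noetherian domain.

**Corollary 4.4.** *For every field $k$, the telescope conjecture fails for $k[H]$.*

*Proof.* Put $K=k(q)$ and $T=K\langle x^{\pm1},y^{\pm1}\rangle/(xy-qyx)$. Then $T\otimes_KT$ is a central localization of $k[H]$. By Lemma 2.3 and Theorem 3.7, it suffices to find a chain of $T$-modules over $K$.

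Put $c_i=(1+q)^i$, and let $M_{2i}=T/T(x-c_i)$ and $M_{2i+1}=T/T(y-c_i)$. On $M_{2i}=K[y^{\pm1}]$, the element $x$ acts diagonally with the distinct eigenvalues $q^nc_i$ for $n\in\mathbb Z$. So $x-c_j$ is bijective for $j\ne i$ and has kernel $K$ for $j=i$. The element $y-c_j$ is injective with cokernel $K$. The computation for $M_{2i+1}$ is symmetric. ∎

## 5 Enveloping algebras and a local-global principle

The enveloping algebra of a nilpotent Lie algebra is stratified by its prime ideals, and a Weyl algebra is attached to each stratum. In this section we show that the telescope conjecture can be checked on these Weyl algebras.

A local-global principle for étale covers was proved in [An14], and a fibrewise criterion over a commutative base is asked for in [AS16, Question 6.1]. Our use of Theorem 2.5 is modelled on the fact that an extension of compactly generated categories, taken among dualizable categories, is compactly generated [Ef24, §3].

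For a prime ideal $\mathfrak p$ of a ring $R$, we write $R(\mathfrak p)$ for the localization of $R/\mathfrak p$ at its nonzero central elements. These elements are not zero divisors.

**Theorem 5.1.** *Let $R$ be a noetherian $k$-algebra of finite global dimension. Suppose that for every prime ideal $\mathfrak p$:*

1. *the bimodule $R(\mathfrak p)$ lies in $\operatorname{loc}(R)\subset D(R\otimes_kR^{\mathrm{op}})$;*
2. *the telescope conjecture holds for $R(\mathfrak p)$.*

*Then the telescope conjecture holds for $R$.*

*Proof.* Let $\mathcal K\subset D(R)$ be smashing, with functors $\Gamma$ and $L$. Let $\mathcal K_0$ be generated by the perfect complexes in $\mathcal K$. Since $\Gamma R$ generates $\mathcal K$, we must show that $\Gamma R\in\mathcal K_0$.

Suppose this is false. Choose a two-sided ideal $\mathfrak p$ which is maximal subject to $\Gamma(R/\mathfrak p)\notin\mathcal K_0$. Every $R/J$-module lies in $\operatorname{loc}(R/J)$, so
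$$\Gamma N\in\mathcal K_0\quad\text{for every module $N$ annihilated by an ideal $J\supsetneq\mathfrak p$.}\tag{$**$}$$
The ideal $\mathfrak p$ is prime. Indeed, suppose that $J_1J_2\subset\mathfrak p$ with $J_1,J_2\supsetneq\mathfrak p$. Then $(**)$ applies to $J_2/\mathfrak p$ and to $R/J_2$, which contradicts the choice of $\mathfrak p$.

Put $\bar R=R/\mathfrak p$ and $Q=R(\mathfrak p)$. In what follows, $z$ runs through the nonzero central elements of $\bar R$. The module $Q/\bar R$ is the directed union of the modules $z^{-1}\bar R/\bar R$. So $(**)$ gives $\Gamma(Q/\bar R)\in\mathcal K_0$, and hence $\Gamma Q\notin\mathcal K_0$.

Let $f:R\to Q$ be the natural map, with extension of scalars $f^*$ and restriction $f_*$. By assumption (1), the functor $f_*f^*=Q\otimes_R^L-$ preserves every localizing subcategory of $D(R)$. In particular it preserves $\mathcal K$ and $\mathcal K^\perp$. It follows that $\Gamma Q\cong f_*f^*\Gamma R$, and that $f_*$ maps $\mathcal K_Q=\operatorname{loc}(f^*\mathcal K)$ into $\mathcal K$.

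By Lemma 2.2 and assumption (2), the category $\mathcal K_Q$ is generated by perfect complexes. Since $f_*f^*\Gamma R\notin\mathcal K_0$, there is a bounded complex $C$ of finitely generated projective $Q$-modules such that
$$f_*C\in\mathcal K,\qquad f_*C\notin\mathcal K_0.$$

Choose a subcomplex $Y\subset C$ of finitely generated $\bar R$-modules which generates $C$ over $Q$. Then $Y$ is compact in $D(R)$, and $f_*C$ is the directed union of the subcomplexes $z^{-1}Y\cong Y$. As $Lf_*C=0$, we obtain
$$\operatorname*{colim}_z\operatorname{Hom}\big(Y,L(z^{-1}Y)\big)=0.$$
Hence, for some $z$, the inclusion $\iota:Y\to z^{-1}Y$ becomes zero in $L(z^{-1}Y)$. It therefore factors through a map $g:Y\to\Gamma(z^{-1}Y)$.

By adjunction, the composite $\Gamma Y\to Y\xrightarrow{g}\Gamma(z^{-1}Y)$ is $\Gamma\iota$. Its cone $\Gamma(z^{-1}Y/Y)$ lies in $\mathcal K_0$ by $(**)$. So in $D(R)/\mathcal K_0$ the object $\Gamma Y$ is a retract of $Y$, and in particular it is compact. Corollary 2.6 now gives $\Gamma Y\in\mathcal K_0$. But then
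$$f_*C\cong\Gamma f_*C\cong\operatorname*{colim}_z\Gamma(z^{-1}Y)$$
lies in $\mathcal K_0$, a contradiction. ∎

We verify the first assumption for enveloping algebras. On a $U(\mathfrak g)$-bimodule, the adjoint action of $\xi\in\mathfrak g$ is $b\mapsto\xi b-b\xi$. We call a $\mathfrak g$-module *unipotent* if each of its elements is annihilated by a power of the augmentation ideal of $U(\mathfrak g)$.

**Lemma 5.2.** *Let $\mathfrak g$ be nilpotent and $U=U(\mathfrak g)$. Every $U$-bimodule $B$ with unipotent adjoint action lies in $\operatorname{loc}(U)\subset D(U\otimes U^{\mathrm{op}})$.*

*Proof.* For a $\mathfrak g$-module $V$, make $U\otimes V$ a bimodule by left multiplication and by
$$(u\otimes v)\xi=u\xi\otimes v-u\otimes\xi v.$$
Its adjoint action is the tensor product of the adjoint action on $U$ with the action on $V$. So it is unipotent whenever $V$ is. In that case $V$ has an exhaustive increasing filtration with trivial quotients. Hence $U\otimes V$ has an exhaustive filtration whose quotients are sums of copies of $U$, and it lies in $\operatorname{loc}(U)$.

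Take for $V$ the adjoint module of $B$. Multiplication $U\otimes V\to B$ is a surjection of bimodules, and its kernel again has unipotent adjoint action. Repeating this gives a resolution of $B$ by objects of $\operatorname{loc}(U)$. The resolution is the colimit of its bounded brutal truncations, so $B\in\operatorname{loc}(U)$. ∎

The strata are described by the following classical theorem.

**Theorem 5.3** (Dixmier, Gelfand–Kirillov, Nouazé–Gabriel; see [Di96, §§4.7, 6.2] and [GK66]). *Let $\mathfrak g$ be a complex nilpotent Lie algebra, and let $2m$ be the maximal dimension of a coadjoint orbit. For every prime ideal $\mathfrak p$ of $U=U(\mathfrak g)$, the ring $U(\mathfrak p)$ is a Weyl algebra $A_r(K)$ over a field $K\supset\mathbb C$. One has $r\le m$, with equality for $\mathfrak p=0$.*

*Proof of Theorem 1.4(1).* If $m\ge2$, the Ore localization $U(0)=A_m(K)$ violates the telescope conjecture by Theorem 1.3(1). So does $U$, by Lemma 2.3.

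If $m\le1$, every $U(\mathfrak p)$ is hereditary and satisfies the conjecture by Theorem 1.2. The adjoint action on $U(\mathfrak p)$ is unipotent, because this holds for $U/\mathfrak p$ and only central elements have been inverted. The ring $U$ is noetherian of finite global dimension. So Lemma 5.2 and Theorem 5.1 apply. ∎

*Proof of Theorem 1.4(2).* Put $U=U(\mathfrak g)$. The flag variety has dimension $N\ge2$. Let $j$ be the inclusion of its open Bruhat cell $\mathbb A^N$. Let $U_0$ be the central reduction of $U$ at the central character of the trivial module.

By the theorem of Beilinson and Bernstein [BB81], [HTT08, §11.2], $U_0$ is the ring of global differential operators on the flag variety, and taking global sections is an equivalence from quasi-coherent $\mathcal D$-modules to $U_0$-modules. We obtain maps
$$f:U\longrightarrow U_0\longrightarrow A_N.$$
Extension and restriction of scalars along the second map correspond to the exact functors $j^*$ and $j_*$. In particular $A_N\otimes^L_{U_0}A_N\cong A_N$. Moreover, $j_*$ preserves holonomic modules [HTT08, §3.2]. So $f_*$ sends holonomic modules to finitely generated $U$-modules, and these are perfect.

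By Kostant's theorem [Ko63], $U$ is free over its centre, which is a polynomial ring in $r=\operatorname{rank}\mathfrak g$ variables. The Koszul resolution gives isomorphisms of bimodules $\operatorname{Tor}_i^U(U_0,U_0)\cong U_0\otimes\Lambda^i\mathbb C^r$. It follows that the complex of bimodules
$$A_N\otimes_U^LA_N\cong A_N\otimes^L_{U_0}(U_0\otimes_U^LU_0)\otimes^L_{U_0}A_N$$
has homology $A_N\otimes\Lambda^i\mathbb C^r$ in degree $i$. The Hochschild cohomology of $A_N$ vanishes in positive degrees [Sr61], so this complex is the direct sum of its homology bimodules. Thus $f^*f_*$ is a nonempty finite sum of shifts of the identity.

Now apply Lemma 2.4 to the category of Corollary 4.2, with $F=f_*$ and $G=f^*$. ∎

## 6 A local ring without Koszul complexes

Over a commutative noetherian local ring, the residue field generates the same localizing subcategory as a Koszul complex. In the terminology of [DGI06], it is proxy-small. We show that this fails completely for the completion of a ring which Stafford and Zhang introduced as a counterexample to the condition $\chi$ of Artin and Zhang. Throughout this section $k$ has characteristic zero.

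**Theorem 6.1** (Stafford–Zhang [SZ94, Theorem 2.3], stated for the opposite ring). *Let $U^{\mathrm{gr}}=k\langle u,w\rangle/(uw-wu-u^2)$, with $u$ and $w$ in degree one. The graded subring $k+wU^{\mathrm{gr}}$ is left and right noetherian.*

Let $U$ be the completion of $U^{\mathrm{gr}}$ with respect to degree. It is a noetherian local domain with topological basis $w^iu^j$. We have $uU=Uu$ and $U/uU=k[[w]]$. In particular, $k$ is a perfect $U$-module and the Ore localization $U[u^{-1}]$ exists. Put
$$I=wU,\qquad S=k+I\subset U.$$
The ring $S$ is a local domain with maximal ideal $I$. It is complete for the degree filtration, and its associated graded ring is that of Theorem 6.1. Hence $S$ is left and right noetherian.

We write $\operatorname{loc}_U(k)\subset D(U)$ and $\operatorname{loc}_S(k)\subset D(S)$ for the localizing subcategories generated by $k$.

**Lemma 6.2.** *The complex $X=U\otimes_S^Lk$ lies in $\operatorname{loc}_U(k)$, and $U[u^{-1}]\otimes_UX=0$.*

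*Proof.* Left multiplication by $w$ is an isomorphism of right $S$-modules $U\cong I$. So $U$ has a resolution by finite free right $S$-modules, and each homology module of $X$ is finite-dimensional. The element $u$ acts nilpotently on such a module. This gives the second assertion.

It follows that $X[1]\cong(U[u^{-1}]/U)\otimes_U^LX$. This is a sequential colimit of iterated extensions of the objects $B_n\otimes_U^LX$, where $B_n=u^{-n}U/u^{1-n}U$. Each $B_n\otimes^L_UX$ is a complex of modules over $U/uU=k[[w]]$. Its homology is finite-dimensional in each degree, because $B_n$ has a two-term finite free resolution as a right module. As $k[[w]]$ is hereditary, this complex is the direct sum of its homology modules. Hence it lies in $\operatorname{loc}_U(k)$. ∎

**Theorem 6.3.** *The subcategory $\operatorname{loc}_S(k)$ is smashing, and extension of scalars induces an equivalence $D(S)/\operatorname{loc}_S(k)\simeq D(U)/\operatorname{loc}_U(k)$.*

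*Proof.* Since $k$ is perfect over $U$, the subcategory $\operatorname{loc}_U(k)$ is smashing. Let $L_U$ be its localization functor. For $Y\in\operatorname{loc}_U(k)^\perp$, Lemma 6.2 gives
$$\operatorname{RHom}_S(k,Y)=\operatorname{RHom}_U(U\otimes_S^Lk,Y)=0.$$
So restriction of scalars maps $\operatorname{loc}_U(k)^\perp$ to $\operatorname{loc}_S(k)^\perp$.

For $X\in D(S)$, consider
$$X\longrightarrow U\otimes_S^LX\longrightarrow L_U(U\otimes_S^LX).$$
The cone of the first map is $(U/S)\otimes_S^LX$. The ideal $I$ annihilates $U/S$ on the left, so this cone is a sum of shifts of $k$. The cone of the second map lies in $\operatorname{loc}_U(k)$, and therefore restricts to an object of $\operatorname{loc}_S(k)$.

Thus $X\mapsto L_U(U\otimes_S^LX)$ is the localization functor with kernel $\operatorname{loc}_S(k)$, and it preserves direct sums. Finally, the restriction functor between the two orthogonals is conservative, and we have just seen that its left adjoint is fully faithful. Hence it is an equivalence. ∎

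*Proof of Theorem 1.5.* By Theorem 6.3, it remains to show that $\operatorname{loc}_S(k)$ contains no nonzero perfect complex. Consider the right module
$$E=U[u^{-1}]/wU[u^{-1}].$$
It is a module over $U[u^{-1}]$, so Lemma 6.2 gives $E\otimes_S^Lk=0$. Hence $E\otimes_S^LC=0$ for all $C\in\operatorname{loc}_S(k)$.

The class $e\in E$ of $1$ is nonzero, because no power of $u$ lies in $wU$. It satisfies $eI=0$.

Let $C$ be a nonzero perfect complex. As $S$ is local, $C$ is represented by a bounded complex of finite free modules whose differentials have entries in $I$. Let $C^a=S^r$ be its nonzero term of lowest cohomological degree. Then $(e,0,\dots,0)\in E\otimes_SC^a$ is a nonzero cycle, and there are no nonzero boundaries in degree $a$. So $E\otimes_S^LC\ne0$, and $C\notin\operatorname{loc}_S(k)$. ∎

We end with a consequence for algebraic $K$-theory. Let $\mathcal Q$ be the category of compact objects of $D(S)/\operatorname{loc}_S(k)$. It plays the role of the perfect complexes on the punctured spectrum. For a commutative noetherian local ring, the fibre of restriction to the punctured spectrum is the $K$-theory of perfect complexes with homology of finite length [TT90]. For $S$ that category is zero, but the fibre is not.

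**Corollary 6.4.** *The map $K_1(S)\to K_1(\mathcal Q)$ is not surjective. Consequently, Efimov's continuous $K_0$ of the dualizable category $\operatorname{loc}_S(k)$ is nonzero, although this category has no nonzero compact object.*

*Proof.* By Theorem 6.3, the map factors through $K_1(U)$. The localization theorem gives an exact sequence
$$K_1(U)\to K_1(\mathcal Q)\to K_0(\operatorname{thick}_U(k))\to K_0(U).$$
The third group is $\mathbb Z$, generated by $[k]$. This class maps to zero, since $K_0(U)=\mathbb Z$ is detected by rank. So the first map is not surjective.

Continuous $K$-theory sends the localization sequence of a smashing subcategory to a fibre sequence [Ef24]. Hence the cokernel of $K_1(S)\to K_1(\mathcal Q)$ embeds into the continuous $K_0$ of $\operatorname{loc}_S(k)$. ∎
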